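\documentclass[11pt]{article}

\usepackage[margin=23mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\calC}{\mathcal C}
\newcommand{\calE}{\mathcal E}
\newcommand{\calG}{\mathcal G}
\newcommand{\calJ}{\mathcal J}
\newcommand{\calN}{\mathcal N}
\newcommand{\calW}{\mathcal W}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A polynomial bound on Tverberg numbers in abstract convexity spaces}
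\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every abstract convexity space with Radon number $r$ has Tverberg number $r_k\le r^{5/2+o(1)}k$. The previous general bound, due to Keller, Parvatikar and Tran, was $O(r^{\lceil\log_2r\rceil}k)$. Our result disproves their conjecture that the optimal coefficient of $k$ is superpolynomial in $r$, and it is within a factor $r^{1/2+o(1)}$ of their lower bound. It follows from a selection theorem, which also gives a colored Tverberg theorem and weak $\varepsilon$-nets whose exponent is polynomial in $r$. No separation axiom is assumed. We also show that the weak Eckhoff bound $r_k=O(rk)$ holds whenever the Helly number is bounded.
\end{abstract}

\section{Introduction}\label{sec:intro}

\subsection{Background}

\paragraph{Radon's theorem and Tverberg's theorem.}
Tverberg~\cite{Tverberg} proved that $(k-1)(d+1)+1$ points of $\R^d$ can always be divided into $k$ groups whose convex hulls share a point. The case $k=2$ is Radon's theorem. An old question is how much of the general case is forced by this special case alone.

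\paragraph{Abstract convexity spaces.}
A \emph{convexity space} $(X,\calC)$ is a nonempty set $X$ with an intersection-closed family $\calC$ of \emph{convex sets} that includes $\emptyset$ and $X$. We write $\conv(P)$ for the smallest convex set containing $P$. The \emph{Tverberg number} $r_k$ is the smallest size at which every multiset of points has a partition into $k$ parts with intersecting hulls, and $r=r_2$ is the \emph{Radon number}. The \emph{Helly number} $h$ is the least integer such that a finite family of convex sets intersects as soon as all its subfamilies of size at most $h$ do. The \emph{colorful Helly number} $h_c$ is the least integer such that, given $h_c$ finite families of convex sets, each with empty intersection, one can choose one set from each so that the chosen sets have empty intersection. Levi~\cite{Levi} showed that $h<r$.

Calder and Eckhoff conjectured that $r_k\le(r-1)(k-1)+1$; see~\cite{Eckhoff}. Jamison~\cite{Jamison} proved $r_k\le r^{\lceil\log_2k\rceil}$, and Bukh~\cite{Bukh} found a counterexample to the conjecture. The relaxed statement $r_k=O(rk)$ became known as the \emph{weak Eckhoff conjecture}; see~\cite{BaranySoberon}.

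\paragraph{Recent works on Tverberg numbers.}
P\'alv\"olgyi~\cite{Palvolgyi}, building on work of Holmsen and Lee~\cite{HolmsenLee}, proved that $r_k$ is linear in $k$. Let $c(r)$ be the least number such that $r_k\le c(r)k$ for all $k$ and all spaces with Radon number $r$. Keller, Parvatikar and Tran~\cite{KPT} showed that
\[
 \Omega(r^2)\le c(r)\le O\bigl(r^{\lceil\log_2r\rceil}\bigr),
\]
so the weak Eckhoff conjecture is false. They conjectured that $c(r)$ grows faster than every polynomial~\cite[Conjecture~8.1]{KPT}.

Polynomial bounds were known under separation axioms. After work of Alon and Smorodinsky~\cite{AlonSmorodinsky} and of Keller and Smorodinsky~\cite{KellerSmorodinsky}, Cho, Holmsen, Jung and Liu~\cite{CHJL} proved $r_k=O(r^2\log r)k$ for $S_3$-separable spaces, and the bound $r_k=O(r^2k)$ was proved for $S_4$-separable spaces in~\cite{KPT}. These proofs rest on convex sets with convex complements, and a general space need not have any nontrivial ones.

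\subsection{Our results}

\subsubsection{Polynomial upper bound on the Tverberg number}
Our main result replaces the quasipolynomial coefficient of~\cite{KPT} by a polynomial one, and so disproves their conjecture.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that every convexity space with Radon number $r\ge3$ and Helly number $h$ satisfies
\[
 r_k\le C\,h^{3/2}\,r\,(\log r)^C\,k\qquad\text{for every }k\ge2 .
\]
In particular, $c(r)\le r^{5/2+o(1)}$.
\end{theorem}

The box spaces of~\cite[Section~5]{KPT} give examples with $r_k=\Omega(hrk)$ for every $h\ge2$. Thus the theorem is optimal up to a factor $\sqrt h\,(\log r)^{O(1)}$. We do not close this remaining gap, and the constant $C$ that we obtain is very large.

\subsubsection{A selection theorem with polynomially many points}
In general spaces, the selection lemma of~\cite[Section~7]{KPT} concerns hulls of $2^{r+O(\log^2r)}$ points. We deduce Theorem~\ref{thm:main} from the following polynomial version.

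\begin{theorem}\label{thm:selection}
Let $(X,\calC)$ have Radon number $r\ge3$ and Helly number $h$. There is an integer $m=O\bigl(h^{3/2}r(\log r)^{O(1)}\bigr)$, with absolute implied constants, such that the following holds. If $S_1,\ldots,S_m$ are independent random points of $X$, each taking finitely many values, then some $x\in X$ satisfies
\[
 \Prob\bigl[x\in\conv\{S_1,\ldots,S_m\}\bigr]\ge\tfrac12 .
\]
\end{theorem}

The proof encodes the random points by a Gaussian vector. When its variance is small, the points are nearly deterministic, and Helly's property supplies $x$. We then increase the variance in tiny steps. To first order, each step is a problem about Euclidean halfspaces in the encoding space. We solve it using the Radon property, through a learning theorem of Alon, Hanneke, Holzman and Moran~\cite{AHHM}, and the colorful Helly bound of~\cite{KPT}.

\subsubsection{The weak Eckhoff bound for bounded Helly number}
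For $S_3$-separable spaces of bounded Helly number, $r_k=O(rk)$ was proved in~\cite{CHJL}. A short separate argument removes the separation axiom.

\begin{theorem}\label{thm:bounded}
Every convexity space with Radon number $r\ge3$ and Helly number $h$ has $r_k=O(h^{h+1}rk)$.
\end{theorem}

\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects notation and quoted results. Section~\ref{sec:linear} solves the problem about halfspaces, and Section~\ref{sec:variance} uses it to increase the variance. Theorem~\ref{thm:selection} is proved in Section~\ref{sec:selection}. Section~\ref{sec:applications} contains the proofs of Theorems~\ref{thm:main} and~\ref{thm:bounded} and further applications. Section~\ref{sec:conclusion} discusses the remaining gap. Logarithms are natural unless a base is shown.

\section{Preliminaries}\label{sec:prelim}

Fix a space $(X,\calC)$ with Radon number $r\ge3$, so that $2\le h<r$.

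\begin{theorem}[{\cite[Theorem~1.1]{KPT}}]\label{thm:colorful}
We have $h_c\le h2^r$. In particular, $hh_c\le e^{2r}$.
\end{theorem}

\paragraph{Parameters.}
The integer $N$ is always larger than a suitable absolute constant, and $\ell=\log N$. The dimension $n$ and the real parameter $L$ satisfy
\begin{equation}\label{eq:parameters}
 h\le n\le N,\qquad L_0:=\sqrt h\,r\,\ell^4\le L\le N .
\end{equation}
Numerical estimates use~\eqref{eq:parameters} and the size of $N$ without further comment. We write $\gamma$ for the standard Gaussian measure on $\R^n$, $W$ for a vector with law $\gamma$, and $\Pi_U$ for the orthogonal projection onto a subspace $U$.

\paragraph{Standard tools.}
Markov's inequality applied to $e^{|\Pi_UW|^2/4}$ gives
\begin{equation}\label{eq:chi}
 \Prob\bigl[|\Pi_UW|^2>t\bigr]\le2^{(\dim U)/2}e^{-t/4}.
\end{equation}
We also use the following four facts.
\begin{itemize}
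\item \emph{Gaussian concentration}~\cite{Ledoux}. Borel sets $A,B\subseteq\R^n$ of positive measure are at distance at most $\sqrt{2\log(1/\gamma(A))}+\sqrt{2\log(1/\gamma(B))}$.
\item \emph{Strassen's theorem}~\cite[Section~11.6]{Dudley}. Let $\rho$ be a probability measure with $\rho(A)\le\gamma(A^t)+\delta$ for all closed $A$, where $A^t$ is the closed $t$-neighborhood of $A$. Then there is a coupling of $S\sim\rho$ and $G\sim\gamma$ with $\Prob[|S-G|>t]\le\delta$.
\item \emph{Bernstein's inequality}~\cite[Chapter~11]{Boas}. If $u:\R\to\mathbb C$ is the Fourier transform of a finite complex measure on $[-1,1]$, then $\sup|u'|\le\sup|u|$.
\item \emph{Maximal bases.} A finite set of vectors contains a basis of its span in which every member of the set has coefficients in $[-1,1]$. Indeed, take a basis of maximal volume and apply Cramer's rule.
\end{itemize}
The last quoted result says that partial concept classes of bounded VC dimension are learnable.

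\begin{theorem}[\cite{AHHM}]\label{thm:learning}
Let $V$ be finite and $\mathcal H\subseteq\{+1,-1,*\}^V$. Suppose that there is no $r$-subset of $V$ on which $\mathcal H$ realizes all $2^r$ sign patterns. For $0<\delta<1/2$ there are $R=O(r\log^2r+\log(1/\delta))$ and a rule that assigns a function $f:V\to\{\pm1\}$ to each sequence in $(V\times\{\pm1\})^R$, with the following property. Let $(v,\varepsilon)\in V\times\{\pm1\}$ be a random pair such that, for some $\varphi\in\mathcal H$, we have $\varphi(v)=\varepsilon$ almost surely. With probability at least $1-\delta$, the function $f$ assigned to $R$ independent copies of this pair has error $\Prob[f(v)\ne\varepsilon]\le1/10$.
\end{theorem}

\paragraph{Bad sequences.}
A map $F:\Omega\to\calC$ on a measurable space is \emph{simple} if it is measurable and has finitely many values. For such a map, only finitely many points of $X$ need to be considered, one for each membership pattern. Hence the optimal points chosen below exist and can be chosen measurably. A sequence $(s_1,\ldots,s_h)\in\Omega^h$ is \emph{bad} if $\bigcap_iF(s_i)=\emptyset$. Given several bad sequences, a collection of their entries is \emph{rainbow} if no two come from the same sequence. The next lemma is a weighted form of the matching argument of Holmsen~\cite{Holmsen}, also used in~\cite{KPT}.

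\begin{lemma}\label{lem:lists}
Let $F:\Omega\to\calC$ be simple.
\begin{enumerate}
\item Let $\pi$ be a finite measure with $\pi\{s:x\notin F(s)\}\ge\tau>0$ for all $x\in X$. Then there is a random bad sequence whose entries all have the same law $\rho\le\pi/\tau$.
\item Any $h_c$ bad sequences have at most $e^{2r}$ entries in total, and one of their at most $e^{2hr}$ rainbow sequences of length $h$ is bad.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Weight each value of $F$ by the measure of its preimage. While the values of positive weight have empty intersection, choose $h$ of them, with repetitions allowed, that have empty intersection. Subtract the same amount of weight for each of these $h$ entries, as much as possible. Each round exhausts a value. At the end some point lies in all remaining values, so the total subtracted weight is at least $\tau$. Pick a round with probability proportional to its amount, order its values at random, and sample from the preimage of each value proportionally to $\pi$.

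(2) The colorful Helly property gives one entry from each sequence such that the corresponding sets have empty intersection. Since $h_c\ge h$, some $h$ of these entries form a bad sequence. The counts follow from Theorem~\ref{thm:colorful}.
\end{proof}

\section{Selection under Linear Constraints}\label{sec:linear}

In this section we prove the following proposition.

\begin{proposition}\label{prop:linear}
Let $F:\R^n\to\calC$ be simple. Let $H(s)=\{v:\ip{g(s)}v\ge a(s)\}$, where the unit vector $g(s)$ and the threshold $a(s)\in[-\infty,\infty]$ are Borel functions of $s$. Suppose that for every $v\in\R^n$ with $|v|\le N^{10}$ there is $x_v\in X$ such that
\[
 v\in H(s)\ \Longrightarrow\ x_v\in F(s).
\]
Call $s$ \emph{deep} if $H(s)$ contains the ball of radius $7\sqrt L$ around $s$. Then some $x\in X$ satisfies
\[
 \gamma\{s:\ s\text{ is deep and }x\notin F(s)\}\le e^{-L}.
\]
\end{proposition}

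\paragraph{Definitions and overview of the proof.}
For a bad sequence $T=(s_1,\ldots,s_h)$ write $g_i=g(s_i)$ and $a_i=a(s_i)$. A pair of vectors $(w_+,w_-)$ \emph{covers $T$ with margin $t$} if
\[
 \max\{\ip{g_i}{w_+},\ip{g_i}{w_-}\}\ge a_i+t\qquad\text{for all }i\in[h].
\]
A subspace $D$ \emph{detects} $T$ if no pair with $|w_\pm|\le N^3$ and $w_+-w_-\perp D$ covers $T$ with margin $3\sqrt L$. Put $\Lambda=hr\ell^4$.

Step~1 uses the Radon property to construct a random subspace, not depending on $T$, that detects each bad $T$ with probability at least $e^{-\Lambda}$. Step~2 shows that this is incompatible with the failure of the proposition.

\paragraph{Step 1: Constructing a detecting subspace.}

\begin{lemma}\label{lem:detect}
There is a random subspace $D$ of dimension at most $h$, taking finitely many values, that detects each bad sequence with probability at least $e^{-\Lambda}$.
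\end{lemma}

\begin{proof}
Let $V$ be a finite $1$-net in the ball of radius $N^{10}$. For $v\in\R^n$, let $[v]$ be a nearest point of $V$, with ties broken in a fixed order. Two disjoint convex sets $C_+,C_-$ label $v\in V$ by $\pm1$ if $x_v\in C_\pm$, and by $*$ otherwise. For any $r$ points of $V$, the sign pattern of a Radon partition of the corresponding points $x_v$ is not realized. So Theorem~\ref{thm:learning} applies to these labelings. We extend each $f:V\to\{\pm1\}$ to $\R^n$ by $f(v)=f([v])$.

Let $\calW$ consist of the vectors with at most $h$ nonzero coordinates, each a multiple of $N^{-5}$ of absolute value at most $N^4$. Then $|\calW|\le N^{11h}$, and its members have norm at most $N^5$. Moreover,
\begin{equation}\label{eq:pool}
 \text{if $\dim U\le h$ and $|w|\le N^3$, then $|\Pi_U(w-w')|\le N^{-4}$ for some $w'\in\calW$.}
\end{equation}
To see this, expand $\Pi_Uw$ in a maximal basis of the projected coordinate vectors. The coefficients have absolute value at most $\|w\|_1\le N^4$, and we round them.

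Let $\lambda=N^8$, let $\gamma_\lambda$ be the law of $\lambda W$, and put $\hat f(\xi)=\int f(v)e^{\mathrm i\ip\xi v}\,d\gamma_\lambda(v)$. Call $\xi$ a \emph{large frequency} of $f$ if $|\hat f(\xi)|\ge\epsilon:=N^{-16h}$. Characters whose frequencies are at least $N^{-7}$ apart have inner product at most $e^{-N^2/2}\le\epsilon^2/2$ in $L^2(\gamma_\lambda)$. If $K$ large frequencies are pairwise that far apart, Cauchy--Schwarz gives $(K\epsilon)^2\le K+K^2\epsilon^2/2$, so $K\le2\epsilon^{-2}$. Thus we can fix a set $\calN_f$ of at most $2N^{32h}$ vectors such that every large frequency of $f$ is within $N^{-7}$ of $\calN_f$.

\emph{The construction.} Take $R=O(r\ell^2)$ from Theorem~\ref{thm:learning} with $\delta=1/(2|\calW|^2)$. Draw independent vectors $y_1,\ldots,y_R\sim\gamma_\lambda$ and independent uniform signs $\varepsilon_1,\ldots,\varepsilon_R$. For each $(w_+,w_-)\in\calW^2$, apply the learning rule to the examples $([y_j+w_{\varepsilon_j}],\varepsilon_j)$, $j\in[R]$. Let $\calN$ be the union of $\{0\}$ and the sets $\calN_f$ for all the resulting functions $f$. Then $|\calN|\le N^{55h}$. Let $D$ be spanned by $h$ independent uniform elements of $\calN$.

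\emph{A change of measure.} Fix a bad sequence $T$ and let $U=\spn(g_1,\ldots,g_h)$. Put
\[
 \phi(v)=\exp\Bigl(-\frac12\sum_i\ip{g_i}v^2\Bigr),\qquad
 Z=\int\phi\,d\gamma_\lambda,\qquad d\nu=Z^{-1}\phi\,d\gamma_\lambda .
\]
Hadamard's inequality gives $Z\ge(1+\lambda^2)^{-h/2}\ge N^{-9h}$. The measure $\nu$ is a centered Gaussian with covariance $(\lambda^{-2}I+\sum_ig_ig_i^{\mathsf T})^{-1}\preceq\lambda^2I$, and each $\ip{g_i}y$ has variance at most $1$ under $\nu$. Let $\nu'$ be $\nu$ conditioned on the event that $|y|\le N^9$ and $|\ip{g_i}y|\le\sqrt L$ for all $i$. By Chebyshev's inequality this event has probability at least $0.99$, so $\nu'\le N^{10h}\gamma_\lambda$.

Call $(w_+,w_-)\in\calW^2$ \emph{relevant} if it covers $T$ with margin $2\sqrt L$. Given such a pair, let $C_+$ be the intersection of the sets $F(s_i)$ with $\ip{g_i}{w_+}\ge a_i+2\sqrt L$, and let $C_-$ be the intersection of the others. These convex sets are disjoint, and for $y\sim\nu'$ they almost surely label $[y+w_\pm]$ by $\pm1$. Therefore, if the $y_j$ were drawn from $\nu'$, then with probability at least $1/2$ the function $f$ of every relevant pair would satisfy
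\begin{equation}\label{eq:advantage}
 \E_{y\sim\nu'}\bigl[f(y+w_+)-f(y+w_-)\bigr]\ge1.6 .
\end{equation}
In the actual construction this event has probability at least $\frac12N^{-10hR}$. Assume that it occurs.

\emph{Finding a frequency.} For a relevant pair and its function $f$, define
\[
 u(w)=Z^{-1}\int f(v)\phi(v-w)\,d\gamma_\lambda(v)
 =\E_{y\sim\nu}\Bigl[f(y+w)\,e^{-\ip yw/\lambda^2-|w|^2/(2\lambda^2)}\Bigr].
\]
The covariance bound gives $|u|\le1$ everywhere. For $|w|\le N^5$, the exponential factor differs from $1$ by $O(N^{-3})$ in $L^1(\nu)$. Hence~\eqref{eq:advantage} gives $u(w_+)-u(w_-)\ge1.5$. Let $c$ be a standard Gaussian vector in $\R^h$ and $\xi_c=\sum_ic_ig_i$. Since $\phi(v)=\E e^{\mathrm i\ip{\xi_c}v}$,
\[
 u(w)=Z^{-1}\,\E\bigl[\hat f(\xi_c)e^{-\mathrm i\ip{\xi_c}w}\bigr].
\]
Restrict this expectation to those $c$ for which $|c|\le N$ and $\xi_c$ is a large frequency. By~\eqref{eq:chi}, this changes $u$ by at most $2\epsilon/Z\le0.01$ everywhere. Along the line $t\mapsto w_-+t(w_+-w_-)$, the restricted function is bounded by $1.01$ and changes by at least $1.48$ between $t=0$ and $t=1$. By Bernstein's inequality, $f$ has a large frequency $\xi$ with
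\begin{equation}\label{eq:frequency}
 \xi\in U,\qquad|\xi|\le N^2,\qquad|\ip\xi{w_+-w_-}|>1 .
\end{equation}

\emph{Detection.} Let $\Xi\subseteq U$ contain one such $\xi$ for each relevant pair. A maximal basis of $\Xi$ has at most $h$ members, each within $N^{-7}$ of a vector in $\calN$. With conditional probability at least $N^{-55h^2}$, the subspace $D$ contains all these approximating vectors. We claim that $D$ then detects $T$.

Suppose that $(w_+,w_-)$ covers $T$ with margin $3\sqrt L$, where $|w_\pm|\le N^3$ and $w_+-w_-\perp D$. Then $|\ip\xi{w_+-w_-}|\le2hN^{-4}$ for all $\xi\in\Xi$. By~\eqref{eq:pool}, there is a relevant pair $(w'_+,w'_-)$ with $|\ip\xi{w'_+-w'_-}|\le2hN^{-4}+2N^{-2}<1$ for all $\xi\in\Xi$. This contradicts~\eqref{eq:frequency}. So $T$ is detected with probability at least $\frac12N^{-10hR-55h^2}\ge e^{-\Lambda}$.
\end{proof}

\paragraph{Step 2: Constructing an undetected covering pair.}
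A few indices will need special treatment, which the next lemma provides. Its proof combines decoupling with Maurey's sampling argument~\cite{Pisier}. We write $G_B=\sum_{i\in B}G_i$.

\begin{lemma}\label{lem:balance}
Let $g_1,\ldots,g_h$ be unit vectors, let $G_1,\ldots,G_h\in\R^n$, and let $J\subseteq[h]$ and $\Gamma>0$. Suppose that $|\ip y{G_B}|\le\Gamma\sqrt{|B|}\,|y|$ whenever $B\subseteq J$ and $y$ is a linear combination of at most $2|J|$ vectors $g_i$ with $i\notin B$. Then there is a vector $c$ with $|c|\le7\Gamma\sqrt h$ such that
\[
 \ip{g_i}{G_{J\setminus\{i\}}+c}\ge-3\Gamma(1+\log_2h)\qquad\text{for all }i\in[h].
\]
\end{lemma}

\begin{proof}
Let $(p_i)$ be a probability vector on $[h]$ and $\bar g=\sum_ip_ig_i$. By the minimax theorem, it suffices to prove
\begin{equation}\label{eq:decouple}
 \Bigl|\sum_{j\in J}\sum_{i\ne j}p_i\ip{g_i}{G_j}\Bigr|\le7\Gamma\sqrt h\,|\bar g|+3\Gamma(1+\log_2h).
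\end{equation}
Sort $J$ by decreasing $p_j$ and cut it into consecutive blocks of sizes $1,2,4,\ldots$, the last one possibly incomplete. In each block $A$ we have $p_j\le1/|A|$. Let $B$ be a uniformly random subset of $A$. Independently, sample $|A|$ independent indices from $(p_i)$, and let $\tilde g$ be the average of $g_i\mathbf 1_{i\notin A}$ over this sample. Put $y=\tilde g+2\sum_{i\in A\setminus B}p_ig_i$. Then
\[
 \E y=\bar g,\qquad\E|y-\bar g|^2\le\frac2{|A|},\qquad
 \sum_{j\in A}\sum_{i\ne j}p_i\ip{g_i}{G_j}=2\,\E\ip y{G_B}.
\]
The hypothesis applies to $y$ and $B$, so the last sum has absolute value at most $2\Gamma\sqrt{|A|}\,|\bar g|+3\Gamma$. There are at most $1+\log_2h$ blocks, and $\sum_A\sqrt{|A|}\le3.5\sqrt h$. This proves~\eqref{eq:decouple}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
Suppose that no such $x$ exists. Lemma~\ref{lem:lists}(1) gives a random bad sequence of deep vectors $S_i$, each with law $\rho\le e^L\gamma$.

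If a closed set $A$ has $\rho(A)>1/(4h)$, then $\gamma(A)\ge e^{-L}/(4h)$, and Gaussian concentration gives $\gamma(A^{2\sqrt L})\ge1-1/(4h)$. By Strassen's theorem we can attach to each $S_i$ a vector $G_i\sim\gamma$ with $\Prob[|S_i-G_i|>2\sqrt L]\le1/(4h)$. Condition on the event that $|S_i-G_i|\le2\sqrt L$ and $|G_i|\le N$ for all $i$. It has probability at least $1/2$. Now each $G_i$ has law at most $2\gamma$, and
\begin{equation}\label{eq:shadow}
 \ip{g_i}{G_i}\ge a_i+5\sqrt L .
\end{equation}

Take $h_c$ independent copies of this conditioned sequence, with the attached vectors. Entries in a rainbow collection are independent. Independently, draw $D$ from Lemma~\ref{lem:detect}. Put $j=\lceil16\Lambda/L\rceil$ and $\Gamma^2=100jr$, and consider two events.
\begin{enumerate}
\item[(i)] For all disjoint sets $B,B'$ of entries with $B\cup B'$ rainbow, $1\le|B|\le2j$ and $|B'|\le4j$, the projection of $G_B$ onto $\spn\{g_i:i\in B'\}$ has norm at most $\Gamma\sqrt{|B|}$.
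\item[(ii)] In every rainbow sequence of length $h$, fewer than $j$ positions are \emph{exposed}. Here position $i$ is exposed if the projection of $G_i$ onto $D+\spn(g_1,\ldots,g_{i-1})$ has norm greater than $\sqrt L$.
\end{enumerate}
By~\eqref{eq:chi}, event~(i) fails with probability at most $(e^{2r}+1)^{6j}2^{4j}e^{-\Gamma^2/4}\le1/2$. Given $D$ and the preceding entries, a position is exposed with probability at most $2^{h+1}e^{-L/4}\le e^{-L/8}$. So~(ii) fails with probability at most $e^{2hr}2^he^{-jL/8}\le e^{-\Lambda}/4$.

By Lemma~\ref{lem:lists}(2), some rainbow sequence is bad. Let $T$ be the first one in a fixed order. Both $T$ and event~(i) are independent of $D$. Hence, with probability at least $e^{-\Lambda}/2-e^{-\Lambda}/4>0$, both events hold and $D$ detects $T$. Fix such an outcome and index the entries of $T$ by $[h]$.

Given a partition $[h]=I_+\sqcup I_-$, let $U_i$ be the span of $D$ and the vectors $g_{i'}$ with $i'\ne i$ on the same side as $i$. Put
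\[
 J=\{i:|\Pi_{U_i}G_i|>\sqrt L\}.
\]
We claim that $|J|\le2j$ for some partition. Include each index of $[h]\setminus\{i\}$ independently with probability $t$. Let $q_i(t)$ be the probability that the projection of $G_i$ onto the span of $D$ and the included vectors $g_{i'}$ has norm greater than $\sqrt L$. This function is nondecreasing in $t$. A uniformly random ordering of $T$ has $\sum_i\int_0^1q_i$ exposed positions on average, so this sum is less than $j$ by~(ii). A uniformly random partition therefore has $\E|J|=\sum_iq_i(1/2)\le2j$, which proves the claim.

Fix such a partition. By~(i), Lemma~\ref{lem:balance} applies and gives a vector $c$. Since $L\ge\sqrt h\,r\ell^4$,
\begin{equation}\label{eq:tradeoff}
 9\Gamma^2(1+\log_2h)^2=O\bigl(hr^2\ell^6/L+r\ell^2\bigr)\le L .
\end{equation}
Define
\[
 w_\pm=G_J+c+\sum_{i\in I_\pm\setminus J}\bigl(G_i-\Pi_{U_i}G_i\bigr).
\]
Then $|w_\pm|\le N^3$ and $w_+-w_-\perp D$. For $i\in I_\pm$, all terms of the last sum with index other than $i$ are orthogonal to $g_i$. Thus, whether or not $i\in J$, we get
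\[
 \ip{g_i}{w_\pm}\ge\ip{g_i}{G_i}-2\sqrt L\ge a_i+3\sqrt L
\]
from Lemma~\ref{lem:balance}, \eqref{eq:tradeoff} and~\eqref{eq:shadow}. So $D$ does not detect $T$, a contradiction.
\end{proof}

\section{Increasing the Variance}\label{sec:variance}

For a simple map $F:\R^n\to\calC$, a center $z\in\R^n$ and $t>0$, put
\[
 \tau(z,t)=\min_{x\in X}\Prob[x\notin F(z+tW)].
\]
Let $\theta=10^{-3}$ and $\sigma=(1+\theta^2)^{-1/2}$. In this section we prove the following.

\begin{proposition}\label{prop:variance}
If $\E\,\tau(\sqrt{1-\sigma^2}\,W,\sigma)\le e^{-L}$, then $\tau(0,1)\le e^{-L/2}$.
\end{proposition}

\paragraph{Definitions and overview of the proof.}
We observe a Gaussian vector $S$ through noise, as in Eldan's stochastic localization~\cite{Eldan}, and argue backwards in time. For each time we define a potential $\psi(s,z)$ such that, for every observation $z$, the sets $F(s)$ of small potential have a common point. Each step involves a diffusion and a drift. The drift is handled by Proposition~\ref{prop:linear}, and the diffusion by the next lemma. We write $P_tf(z)=\E f(z+\sqrt t\,W)$, and use the standard identities
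\begin{equation}\label{eq:derivatives}
 \nabla P_tf(z)=t^{-1/2}\,\E\bigl[f(z+\sqrt t\,W)\,W\bigr],\qquad
 \nabla^2P_tf(z)=t^{-1}\,\E\bigl[f(z+\sqrt t\,W)(WW^{\mathsf T}-I)\bigr].
\end{equation}

\begin{lemma}\label{lem:heat}
For $i\in[h]$ and $t\ge0$, let $u_i(t,z)$ be a finite sum of terms $(t_0+t)^{h/2}P_{t_0+t}f(z)$, where each term has its own $t_0>0$ and its own bounded Borel function $f\ge0$. If $\max_iu_i(0,z)\ge1$ for all $z$, then $\max_iu_i(t,z)\ge1$ for all $z$ and all $t\ge0$.
\end{lemma}

\begin{proof}
By~\eqref{eq:derivatives}, $\nabla^2P_tf\succeq-t^{-1}(P_tf)I$. Together with the heat equation, this gives
\[
 \partial_tu_i\ge\tfrac12\tr(\Pi\,\nabla^2u_i)
\]
for every orthogonal projection $\Pi$ of rank $n-h$. Fix an integer $p\ge2$ and $\epsilon,t_1>0$, and put $\Phi=\sum_iu_i^p$. The function $\Phi+\epsilon|z|^2+2\epsilon nt$ attains its minimum on $[0,t_1]\times\R^n$.

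Suppose that it does so at a point with $t>0$. There we have $\partial_t\Phi\le-2\epsilon n$ and $\nabla^2\Phi\succeq-2\epsilon I$. Choose $\Pi$ to annihilate all $h$ gradients $\nabla u_i$ at this point. Then $\partial_t\Phi\ge\frac12\tr(\Pi\nabla^2\Phi)\ge-\epsilon n$, a contradiction. So the minimum is attained at $t=0$ and is at least $1$. Letting $\epsilon\to0$ gives $\Phi\ge1$, and letting $p\to\infty$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:smooth}
If $e^{-L}\le f\le1$, then $|\nabla P_tf|\le3\sqrt{L/t}\;P_tf$ and $\|\nabla^2P_tf\|_{\mathrm{op}}\le(5L/t)\,P_tf$.
\end{lemma}

\begin{proof}
Reweight the law of $W$ by the density $f(z+\sqrt t\,W)/P_tf(z)$, which is at most $e^L$. For a unit vector $v$ we have $\E e^{\ip Wv^2/4}=\sqrt2$. By Jensen's inequality, the reweighted mean of $\ip Wv^2$ is at most $4\log(\sqrt2e^L)\le5L$. Now apply~\eqref{eq:derivatives}.
\end{proof}

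\begin{proof}[Proof of Proposition~\ref{prop:variance}]
Put $M=N^{50}$, $\eta=M^{-4}$, $\delta=(1-\eta)/M$ and $\alpha=\theta/M$. For $0\le d\le M$ put
\[
 t_d=\eta+d\delta,\qquad\beta_d=\frac{\alpha L}{\sqrt{t_d}},\qquad
 \omega_d=2h\Bigl(\frac{t_d}\eta\Bigr)^{h/2}e^{50(\beta_1+\cdots+\beta_d)},\qquad
 Z_d=d\alpha S+\sqrt{t_d}\,W,
\]
where $S,W\sim\gamma$ are independent.

For $j=M,M-1,\ldots,0$ we construct a Borel set $E_j\subseteq\R^n\times\R^n$ with $\Prob[(S,Z_j)\in E_j]\le2e^{-L}$. We put $f_j=\max(\mathbf 1_{E_j},e^{-L})$ and
\[
 \psi_j(s,z)=\sum_{d=0}^{M-j}\omega_d\,(P_{t_d}f_{j+d})(s,z+d\alpha s).
\]
Here and below, $P_t$ and $\nabla$ act on the second variable. We maintain the following invariant:
\begin{equation}\label{eq:invariant}
 \max_i\psi_j(s_i,z)\ge1\quad\text{for every $z$ and every bad sequence with all $|s_i|\le N$.}
\end{equation}

\emph{The case $j=M$.} Given $Z_M=\theta S+W$, the vector $S$ is Gaussian with covariance $\sigma^2I$, and its conditional mean has the law of $\sqrt{1-\sigma^2}\,W$. By the hypothesis, there are points $x_z$ such that $(S,Z_M)$ lies in $E_M=\{(s,z):x_z\notin F(s)\}$ with probability at most $e^{-L}$. Every bad sequence has $\sum_if_M(s_i,\cdot)\ge1$, which gives~\eqref{eq:invariant}.

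\emph{Diffusion.} Assume~\eqref{eq:invariant} for $j+1$. For $1\le d\le M-j$ put
\[
 \phi_d(s,z)=\omega_de^{-50\beta_d}\,(P_{t_d}f_{j+d})(s,z+(d-1)\alpha s),\qquad
 \phi=\sum_d\phi_d,\qquad\chi=\sum_d\beta_d\phi_d>0 .
\]
Since $\omega_de^{-50\beta_d}=\omega_{d-1}(t_d/t_{d-1})^{h/2}$, Lemma~\ref{lem:heat} with $t=\delta$ shows that~\eqref{eq:invariant} holds with $\phi$ in place of $\psi_j$.

For $d\ge1$ we have $t_d\ge1/(2M)$. By Lemma~\ref{lem:smooth}, shifting $z$ by at most $\alpha N^{11}$ changes $\phi_d$ by a factor of at most $2$. For such a shift, the remainder in the first-order Taylor expansion of $\phi_d$ is at most $5LN^{22}\alpha^2\phi_d/t_d\le\beta_d\phi_d$. Thus, for $|v|\le N^{11}$,
\begin{equation}\label{eq:taylor}
 \bigl|\phi(s,z+\alpha v)-\phi-\alpha\ip{\nabla\phi}v\bigr|\le\chi,
 \qquad\alpha\sqrt L\,|\nabla\phi|\le3\chi,
\end{equation}
where functions without arguments are evaluated at $(s,z)$.

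\emph{Drift.} Fix $z$ with $|z|\le N$. Put
\[
 H_z(s)=\{v:\phi+\alpha\ip{\nabla\phi}v+2\chi\le1\}\quad\text{if }|s|\le N,
\]
and $H_z(s)=\emptyset$ otherwise. If $|v|\le N^{11}$ and $v\in H_z(s)$, then $\phi(s,z+\alpha v)<1$ by~\eqref{eq:taylor}. So for each such $v$, the vectors $s$ with $v\in H_z(s)$ contain no bad sequence. By Helly's property, their sets $F(s)$ have a common point.

Given $Z_j=z$, the vector $S$ has the law of $\mu+\sigma'W$, where $0<\sigma'\le1$ and $|\mu|\le|z|$, because $j\alpha\le t_j$. Call $s$ \emph{$z$-deep} if $H_z(s)$ contains the ball of radius $7\sqrt L$ around $s$. Apply Proposition~\ref{prop:linear} after the substitutions $s=\mu+\sigma's'$ and $v=\mu+\sigma'v'$. It gives a point $x_z$ such that
\[
 \Prob\bigl[S\text{ is $z$-deep and }x_z\notin F(S)\ \big|\ Z_j=z\bigr]\le e^{-L}.
\]
Let $E_j$ consist of the pairs $(s,z)$ for which either $|z|>N$, or $s$ is $z$-deep and $x_z\notin F(s)$. By~\eqref{eq:chi}, $\Prob[(S,Z_j)\in E_j]\le2e^{-L}$.

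\emph{Checking the invariant.} Take a bad sequence with all $|s_i|\le N$, and any $z'\in\R^n$. If $2h(P_\eta f_j)(s_i,z')\ge1$ for some $i$, then the term $d=0$ gives~\eqref{eq:invariant} at $z'$. Otherwise, the random point $z=z'+\sqrt\eta\,W$ has some $(s_i,z)\in E_j$ with probability less than $1/2$. Hence there is $z$ with $|z-z'|\le\sqrt{2n\eta}\le\alpha$ such that no $(s_i,z)$ lies in $E_j$.

Some entry $s=s_i$ has $x_z\notin F(s)$, so this $s$ is not $z$-deep. By~\eqref{eq:taylor} and Lemma~\ref{lem:smooth},
\begin{align*}
 1&<\phi+\alpha\ip{\nabla\phi}s+7\alpha\sqrt L\,|\nabla\phi|+2\chi
 \ \le\ \phi(s,z+\alpha s)+24\chi\\
 &\le\sum_{d\ge1}(1+48\beta_d)\,\phi_d(s,z+\alpha s)
 \ \le\ \sum_{d\ge1}e^{50\beta_d}\phi_d(s,z'+\alpha s)\ \le\ \psi_j(s,z').
\end{align*}
This completes the induction.

\emph{Conclusion.} By~\eqref{eq:invariant} and Helly's property, some point lies in all $F(s)$ with $|s|\le N$ and $\psi_0(s,0)<1$. Since $\sum_{d=1}^M\beta_d\le3\theta L$, we have $\omega_d\le2hN^{100h}e^{0.15L}$. By Markov's inequality,
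\[
 \tau(0,1)\le\Prob[|S|>N]+\sum_{d=0}^M\omega_d\,\E f_d(S,Z_d)
 \le e^{-L}+6h(M+1)N^{100h}e^{-0.85L}\le e^{-L/2}.\qedhere
\]
\end{proof}

\begin{remark}
Discarding $h$ directions of the Hessian in Lemma~\ref{lem:heat} is in the spirit of the level-set treatment of mean curvature flow in higher codimension~\cite{AmbrosioSoner}. It is what allows so many steps here. A union bound over the $h$ entries of a bad sequence would lose a factor $h$ at every step.
\end{remark}

\section{Proof of the Selection Theorem}\label{sec:selection}

\paragraph{Definitions and overview of the proof of Theorem~\ref{thm:selection}.}
Let $N=r^A$, where the integer $A$ is a large absolute constant. Let $\kappa$ be the least integer with $\sigma^\kappa\le\ell^{-2}$, and put
\[
 m=\lceil8^{\kappa+1}hL_0\rceil,\quad b=\sqrt h\,r,\quad Q_0=4h^2m,\quad
 Q=(eQ_0)^4,\quad q=\lceil hmQ\rceil,\quad n=mhq .
\]
We have $8^\kappa=\ell^{O(1)}$ and $n\le(r\ell)^{O(1)}$, with constants independent of $A$. Thus $n\le N$ when $A$ is large, and $m$ has the size stated in Theorem~\ref{thm:selection}.

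An \emph{array} consists of $m$ \emph{blocks}, each a multiset of $hq$ points of $X$. A \emph{transversal} picks one point from each block. Step~1 proves a robust version of the theorem for a random transversal of an array. Step~2 passes to arbitrary distributions by hiding a bad sequence inside a random array.

\paragraph{Step 1: Selection from an array.}

\begin{proposition}\label{prop:array}
For every array $Y$ there is $x_Y\in X$ with the following property. With probability at least $1-e^{-L_0}$, a uniformly random transversal has $x_Y$ in its hull after the deletion of any $\lfloor b\rfloor$ or fewer of its points.
\end{proposition}

\begin{proof}
Index the coordinates of $\R^n$ by the points of $Y$. A vector $s$ determines a transversal: in each block take the \emph{winner}, the first point with the largest coordinate. For $s\sim\gamma$ this transversal is uniform. Let $F(s)$ be the intersection of its hulls after all deletions of at most $b$ points. Put
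\[
 \tau_j=\E\,\tau(\sqrt{1-\sigma^{2j}}\,W,\sigma^j).
\]
We prove $\tau_j\le\exp(-8^jL_0)$ for $j=\kappa,\ldots,0$. The case $j=0$ is the proposition.

For $j=\kappa$, write $t=\sigma^\kappa\le\ell^{-2}$ and $s=\sqrt{1-t^2}\,Z+tW$, with $Z,W\sim\gamma$ independent. Call a block \emph{clear} if the two largest coordinates of $Z$ in it differ by at least $1/\ell$. Let $\varphi$ and $\Phi$ be the standard normal density and distribution function, and let $\zeta$ be the maximum of $hq$ independent standard normals. Since $\E\zeta\le\sqrt{2\ell}$, Jensen's inequality shows that a block is clear with probability
\[
 hq\int\varphi(y+1/\ell)\,\Phi(y)^{hq-1}\,dy=\E\,e^{-\zeta/\ell-1/(2\ell^2)}\ge0.9 .
\]
By Hoeffding's inequality, there are $m'\ge m/2$ clear blocks except with probability $e^{-m/4}$. Fix such a $Z$, and consider its $m'$ winners in the clear blocks. Any $h$ subcollections that each omit fewer than $m'/h$ winners have a common member. By Helly's property, some point $x$ lies in the hulls of all such subcollections.

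Since $b\le m'/(2h)$, we have $x\in F(s)$ unless $s$ and $Z$ have different winners in at least $m'/(2h)$ clear blocks. These changes are independent, and each has probability at most $p:=Ne^{-\ell^2/8}\le1/(2e^2h)$. So $\Prob[x\notin F(s)\mid Z]\le(2ehp)^{m'/(2h)}\le e^{-m/(4h)}$. Therefore
\[
 \tau_\kappa\le e^{-m/4}+e^{-m/(4h)}\le e^{-m/(8h)}\le\exp(-8^\kappa L_0).
\]

Now let $j<\kappa$ and $L=4\cdot8^jL_0$, which satisfies~\eqref{eq:parameters}. Assume that $\tau_{j+1}\le e^{-2L}$. For $z$ with the law of $\sqrt{1-\sigma^{2j}}\,W$, Markov's inequality shows that the map $s\mapsto F(z+\sigma^js)$ satisfies the hypothesis of Proposition~\ref{prop:variance} except with probability $e^{-L}$. Hence $\tau_j\le e^{-L}+e^{-L/2}\le e^{-L/4}$, as required.
\end{proof}

We fix a choice of $x_Y$ that depends only on the blocks as multisets.

\paragraph{Step 2: Passing to arbitrary distributions.}

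\begin{proof}[Proof of Theorem~\ref{thm:selection}]
Let $\mu_p$ be the law of the $p$th point, and let $\pi=\mu_1\times\cdots\times\mu_m$, regarded as a measure on its finite support. We call an element $S$ of the support a \emph{row}, and put $F(S)=\conv\{S_1,\ldots,S_m\}$. Suppose that the conclusion fails.

\emph{Many bad sequences are safe.} Consider a row $S$, a set $B\subseteq[m]$ with $|B|\le b$, and a list $\calJ$ of at most $3\sqrt h$ further rows. Form an array $Y$ whose $p$th block contains $S_p$ if $p\notin B$, contains $S'_p$ for each $S'\in\calJ$, and is filled up with independent samples from $\mu_p$. Call $(S,B,\calJ)$ \emph{safe} if
\[
 \Prob_Y[x_Y\notin F(S)]\le1/(50h^2).
\]
Suppose that all these rows are independent with law $\pi$. Given the blocks of $Y$, the points $(S_p)_{p\notin B}$ are distributed as a uniform transversal with the blocks in $B$ deleted. By Proposition~\ref{prop:array} and Markov's inequality, the triple is unsafe with probability at most $50h^2e^{-L_0}$.

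Lemma~\ref{lem:lists}(1) gives a random bad sequence whose rows have law at most $2\pi$. Take $h_c$ independent copies of it. There are $\exp(O(\sqrt h\,r\ell))$ triples formed from rainbow collections of their entries. Each is unsafe with probability at most $2^{3\sqrt h+1}\cdot50h^2e^{-L_0}$, so with probability at least $1/2$ all are safe.

Let $\calE_0$ be the set of bad sequences in which all triples formed from distinct positions are safe. From now on, $\Prob$ refers to $\pi^h$ unless stated otherwise. Lemma~\ref{lem:lists}(2) gives $e^{2hr}2^h\,\Prob[\calE_0]\ge1/2$, so $\Prob[\calE_0]\ge e^{-3hr}$.

\emph{Removing predictable cells.} View a sequence $T$ of $h$ rows as an $h\times m$ matrix. Let $R_i$ be the set of cells in row $i$, and let $R_I=\bigcup_{i\in I}R_i$. Starting from $\calE_0$ and $K_0=\emptyset$, we construct decreasing events $\calE_l$ and increasing sets of cells $K_l$.

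For a set $U$ of cells, put $\nu^l_U(T)=\Prob[\calE_l\mid T_U]$. A pair $(i,U)$ is \emph{heavy} at $T\in\calE_l$ if $U$ is nonempty, disjoint from $K_l\cup R_i$, and
\[
 \nu^l_{K_l\cup R_i\cup U}(T)\ge Q^{|U|}\,\nu^l_{K_l\cup R_i}(T).
\]
It is \emph{minimal} if no $(i,U')$ with $U'\subsetneq U$ is heavy at $T$. If at least half of $\calE_l$, by measure, has no heavy pair, we stop. Otherwise, since $\sum_{u\ge1}h(hm)^uQ_0^{-u}<1/2$, some pair $(i_l,U_l)$ is minimal heavy on a subset $\calE_{l+1}$ of relative measure at least $Q_0^{-|U_l|}$. Form $K_{l+1}$ by adding $U_l$ to $K_l$, and then adding all of every row that has more than $b$ cells in the resulting set. We call such rows \emph{full}. The process stops because $K_l$ grows.

Let $\calE$ and $K$ be the final event and set, and let $u=\sum_l|U_l|$. Then $\Prob[\calE]\ge e^{-3hr}Q_0^{-u}$. By averaging over a uniformly random $I\subseteq[h]$, we can fix $I$ with $\sum_{l:\,i_l\in I}|U_l\setminus R_I|\ge u/4$. For each $l$ with $i_l\in I$, consider the ratio
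\[
 \nu^l_{K_l\cup R_{i_l}\cup U_l}\big/\nu^l_{K_l\cup R_{i_l}\cup(U_l\cap R_I)},
\]
with $0/0=0$. It is determined by the cells in $R_I\cup K_{l+1}$, and its conditional mean given the cells in $R_I\cup K_l$ is at most $1$. So the product of these ratios has mean at most $1$. By minimality, on $\calE$ the $l$th ratio is at least $Q^{|U_l\setminus R_I|}$. Hence $\Prob[\calE]\le Q^{-u/4}=(eQ_0)^{-u}$, which gives $u\le3hr$. In particular, there are at most $3hr/b=3\sqrt h$ full rows.

\emph{Hiding the sequence in an array.} Draw $T$ conditioned on $\calE$. Let $\calG$ be the event that $T$ has no heavy pair at the final stage; it has probability at least $1/2$. For every cell $c=(i,p)$, draw a group $Y_{c,1},\ldots,Y_{c,q}$ of independent samples from $\mu_p$. Replace a uniformly random member of the group by $T_c$, unless $c$ belongs to $K$ and its row is not full. Let the $p$th block of $Y$ consist of the $h$ groups in column $p$.

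Fix $i$ and condition on $T_{K\cup R_i}$. Let $O$ be the set of remaining cells. Let $\rho$ be the density, relative to the product measure, of the conditional law of $T_O$ restricted to $\calG$. Its total mass is at most $1$. By the definition of $\calG$, its marginal density on each $U\subseteq O$ satisfies $\rho_U\le Q^{|U|}$.

Compare our experiment with the one in which no replacement is made in the groups indexed by $O$. In that experiment, $x_Y\notin F(T_{R_i})$ has probability at most $1/(50h^2)$. Indeed, this is the safety condition for row $i$, with $\calJ$ the other full rows and $B$ the at most $b$ columns where row $i$ was not inserted.

Restricted to $\calG$, the law of the groups in our experiment has density
\[
 \Delta=\E_a\,\rho\bigl((Y_{c,a_c})_{c\in O}\bigr)
\]
relative to the comparison experiment, where $a$ is uniform in $[q]^O$. Let $U$ be the set of cells where two independent copies of $a$ agree. It contains each cell independently with probability $1/q$. In the comparison experiment we therefore have
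\[
 \E\Delta^2=\E_U\,\E\rho_U^2\le\E_U\,Q^{|U|}\le(1+Q/q)^{hm}\le e .
\]
By Cauchy--Schwarz, in our experiment the probability that $\calG$ holds and $x_Y\notin F(T_{R_i})$ is at most $\sqrt{e/(50h^2)}<1/(4h)$. Since $T$ is bad, $x_Y\notin F(T_{R_i})$ always holds for some $i$. So $\calG$ has probability less than $1/4$, a contradiction.
\end{proof}

\begin{remark}
The removal of predictable cells is modeled on the density-restoring arguments of communication complexity~\cite{GLMWZ}. The second moment computation for a planted sample follows the approach to the spread lemma in~\cite{MNSZ}.
\end{remark}

\section{Applications}\label{sec:applications}

Throughout this section, $m$ is the integer from Theorem~\ref{thm:selection}. In separable spaces, analogues of the next two theorems were proved in~\cite{CHJL,KellerSmorodinsky}.

\paragraph{Tverberg and colored Tverberg theorems.}

\begin{theorem}\label{thm:colored}
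Any $m$ color classes of $2k$ points each have $k$ disjoint transversals whose hulls share a point.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:selection} to independent uniform points of the classes, obtaining $x$. Order each class independently at random. This divides the points into $2k$ transversals, each uniformly distributed. The expected number of them with $x$ in their hull is at least $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Divide $2mk$ given points into $m$ classes of size $2k$, apply Theorem~\ref{thm:colored}, and add the unused points to any part. Thus $r_k\le2mk$.
\end{proof}

\paragraph{Weak $\varepsilon$-nets.}
The following improves the exponent $2^{r+O(\log^2r)}$ of~\cite[Section~7]{KPT} to $r^{5/2+o(1)}$.

\begin{theorem}
For every finite nonempty multiset $P$ and $0<\varepsilon\le1$, there are at most $2\varepsilon^{-m}$ points of $X$ that pierce every convex set containing at least $\varepsilon|P|$ points of $P$.
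\end{theorem}

\begin{proof}
We use the greedy argument of~\cite{ABFK}. While some such convex set $C$ is not pierced, add the point given by Theorem~\ref{thm:selection} for $m$ uniform points of $P\cap C$. It lies in the hulls of at least $\frac12\varepsilon^m|P|^m$ ordered $m$-tuples of $P$. These hulls are contained in $C$, so none of them was pierced earlier.
\end{proof}

\paragraph{Spaces with bounded Helly number.}
This argument is independent of Sections~\ref{sec:linear}--\ref{sec:selection}.

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
Take $h_c$ independent uniform $h$-colorings of $3h^{h+1}r$ given points. Any $h$ color classes from distinct colorings fail to share a point with probability at most $e^{-3hr}$. There are at most $e^{2hr}$ such choices, so in some outcome all of them share a point. By Lemma~\ref{lem:lists}(2), one of the colorings then has intersecting hulls. Hence $r_h\le3h^{h+1}r$. Now use the inequality $r_k\le20k\bigl(r_h+h\log(4h^2h_c)\bigr)$ of~\cite[Theorem~3.1]{KPT} together with Theorem~\ref{thm:colorful}.
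\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

Theorem~\ref{thm:main} and the construction of~\cite{KPT} give
\[
 \Omega(r^2)\le c(r)\le r^{5/2}(\log r)^{O(1)} .
\]
We were unable to decide whether the lower bound is the truth.

\begin{question}
Does every convexity space satisfy $r_k=O(hrk)$? In particular, is $c(r)=O(r^2)$?
\end{question}

The factor $\sqrt h$ arises in~\eqref{eq:tradeoff}. Ignoring logarithms, the subspace $D$ can expose $j\approx hr/L$ entries of a bad sequence, while Lemma~\ref{lem:balance} handles $j$ entries only when $L\gtrsim jr$. Together these conditions require $L\gtrsim\sqrt h\,r$. A similar balance appears in Step~2 of Section~\ref{sec:selection}. It would be interesting to know whether this loss reflects a property of some non-separable spaces or only a limitation of the method.

\end{document}
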